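\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Cotangent bundles and s-cobordisms]{Cotangent bundles determine 4-manifolds up to smooth s-cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

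\maketitle

\emph{Abstract}: This note contains three results. The first says that a closed exact Lagrangian in the cotangent bundle of a closed 4-manifold is smoothly s-cobordant to the zero section, whatever the fundamental group. The second answers in the affirmative the question of whether cotangent bundles can detect exotic smooth structures in dimension four. A circle sum with the Cappell-Shaneson mapping torus keeps the homeomorphism type of a 4-manifold and the diffeomorphism type of its cotangent bundle, but it can change the symplectomorphism type of the latter. The third provides arbitrarily many closed 4-manifolds that are homeomorphic and stably diffeomorphic, and whose cotangent bundles are diffeomorphic and pairwise non-symplectomorphic.

\section{Introduction}

Abouzaid \cite{Abouzaid} showed that the cotangent bundles of certain exotic spheres are not symplectomorphic to that of the standard sphere; see also \cite{EKS}. The question behind his theorem goes back to Arnold and Eliashberg: how much of the smooth structure of a closed manifold $M$ is remembered by the symplectic manifold $T^*M$? We know of no pair of homeomorphic closed 4-manifolds in the literature that is distinguished in this way. Our first result is a general constraint in dimension four. Manifolds are smooth throughout, and a \emph{nearby Lagrangian} is a closed exact Lagrangian submanifold of the cotangent bundle of a closed connected manifold.

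\begin{thm}\label{Theorem A}
Let $M$ be a closed connected 4-manifold and let $L\subset T^*M$ be a nearby Lagrangian. There is a smooth s-cobordism between $L$ and $M$ whose induced homotopy equivalence is the projection $L\to M$. In particular, closed 4-manifolds with symplectomorphic cotangent bundles are smoothly s-cobordant.
\end{thm}

Abouzaid-Kragh \cite{AK} proved that the projection $L\to M$ is a simple homotopy equivalence in every dimension. The closest earlier result is due to Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK}, who showed that its normal invariant is 2-torsion. Related bordism constraints were found by Porcelli-Smith \cite{PS} and \'Alvarez-Gavela \cite{AG}. Theorem \ref{Theorem A} goes past the normal invariant. It produces a normal bordism from $L$ to $M$ whose surgery obstruction vanishes.

Our examples come from the method that Bais-Torres \cite{BT} use to study twisting operations, which originates with Cappell-Shaneson \cite{CS} and Stolz \cite{Stolz}. A circle sum with a certain mapping torus $M_A$ preserves the homeomorphism type and shifts the $\eta$-invariant, and so it changes the $\Pin^+$-bordism class. Theorem \ref{Theorem A} makes this bordism class an invariant of the cotangent bundle. Say that two cotangent bundles are \emph{formally symplectomorphic} if there is a diffeomorphism between them under which the canonical symplectic forms are homotopic through non-degenerate 2-forms.

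\begin{thm}\label{Theorem B}
Let $M$ be a closed non-orientable 4-manifold with $\pi_1(M)=\Z/2$ and with a $\Pin^+$-structure such that $\eta(M)\neq\pm\frac12 \bmod 2\Z$. Let $M'=M\#_{S^1}M_A$, which is homeomorphic to $M$.

$\bullet$ The cotangent bundles $T^*M$ and $T^*M'$ are formally symplectomorphic.

$\bullet$ They are not symplectomorphic. Neither of $M$ and $M'$ embeds as an exact Lagrangian in the cotangent bundle of the other.
\end{thm}

This applies to $\R P^4$, for which $M'$ is Cappell-Shaneson's exotic projective space $Q$. It also applies to the 2-sphere bundle $S(2\gamma\oplus\R)$ over $\R P^2$ and to $\R P^4\#_{S^1}\R P^4$, for which $M'$ is the manifold $Y$, respectively $Z$, of \cite{BT}. The normal invariants in these examples have order two, so being 2-torsion does not obstruct them.

Manifolds that are normally bordant and have the same Euler characteristic are stably diffeomorphic \cite{Kreck}. Our last result shows that cotangent bundles see more than the stable diffeomorphism class. For $0\le i\le \ell$, let $R_i$ be the connected sum of $i$ copies of $Q$ and $\ell-i$ copies of $\R P^4$.

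\begin{thm}\label{Theorem C}
For every $\ell\geq 1$, the 4-manifolds $R_0,\ldots,R_\ell$ satisfy the following properties.
\begin{enumerate}
\item They are homeomorphic, and $R_i$ is stably diffeomorphic to $R_{i'}$ whenever $i-i'$ is even.
\item Their cotangent bundles are formally symplectomorphic.
\item Their cotangent bundles are pairwise non-symplectomorphic. If $i\neq i'$, then $R_i$ has no exact Lagrangian embedding in $T^*R_{i'}$.
\end{enumerate}
\end{thm}

All of our examples are non-orientable. Theorem \ref{Theorem A} does not separate s-cobordant manifolds, and these include all pairs of homeomorphic simply connected 4-manifolds \cite{Wall1}. We do not address its converse.

The proof of Theorem \ref{Theorem A} starts from the generating functions of Abouzaid-Courte-Guillermou-Kragh \cite{ACGK}. Combining these with low-degree computations in the algebraic K-theory of spaces is an idea that appears in \cite{AG, Kragh}. Deforming a generating function of $L$ to one of the zero section gives a normal bordism. The main step is Proposition \ref{Proposition Vanishing}, where the double points of this bordism supply an algebraic null-cobordism of its surgery kernel. It is a quadratic refinement of the duality for difference functions studied by Fuchs-Rutherford \cite{FR} and Sabloff-Traynor \cite{ST}.

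Here is a guide to the note. Section \ref{Section Circle} recalls circle sums, and Section \ref{Section Formal} compares cotangent bundles formally. Generating functions are discussed in Section \ref{Section Tubes}. Sections \ref{Section Kernel} and \ref{Section Vanishing} contain the surgery theory, and Section \ref{Section Sums} deals with the manifolds $R_i$. The three theorems are proven in Section \ref{Section Proofs}.

\section{Background, tools and constructions}

\subsection{Circle sums and the $\eta$-invariant}\label{Section Circle}
Let $M_A$ be the mapping torus of the diffeomorphism of $T^3$ given by
\[
A=\begin{pmatrix}0&1&0\\0&0&1\\-1&1&0\end{pmatrix}.
\]
Let $M$ be non-orientable with $\pi_1(M)=\Z/2$. To form $M\#_{S^1}M_A$, remove tubular neighborhoods of an essential loop in $M$ and of the zero section of $M_A$, and identify the boundaries as in \cite[Section 2]{BT}.

The $\eta$-invariant is a homomorphism $\Omega_4^{\Pin^+}\to\R/2\Z$. If $M$ as above admits a $\Pin^+$-structure, then it admits exactly two. They have opposite $\eta$-invariants, which we denote by $\pm\eta(M)$.

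\begin{theorem}\label{Theorem Stolz}
Cappell-Shaneson \cite{CS}, Hambleton-Kreck-Teichner \cite{HKT}, Stolz \cite{Stolz}; cf. \cite[Section 2]{BT}. Let $M$ be a closed non-orientable 4-manifold with $\pi_1(M)=\Z/2$ that admits a $\Pin^+$-structure.

$\bullet$ The circle sum $M\#_{S^1}M_A$ is homeomorphic to $M$, and its $\eta$-invariants are $\pm(\eta(M)+1)$.

$\bullet$ We have $\eta(\R P^4)=\pm\frac18$ and $\eta(K3)=1$.

$\bullet$ The Euler characteristic and $\pm\eta(M)$ determine the stable diffeomorphism class of $M$.
\end{theorem}

\subsection{Cotangent bundles up to formal symplectomorphism}\label{Section Formal}
The following proposition uses only standard flexible techniques; cf. \cite{Knapp} for the diffeomorphism type of the cotangent bundle of a 4-manifold.

\begin{proposition}\label{Proposition Formal}
If $f:L\to M$ is a simple homotopy equivalence of closed connected non-orientable 4-manifolds, then $T^*L$ and $T^*M$ are formally symplectomorphic.
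\end{proposition}

\begin{proof}
The stable bundle $f^*TM-TL$ has trivial Stiefel-Whitney classes, so it is trivial over the 3-skeleton. It therefore comes from an element of $H^4(L;\pi_4(BO))=\Z/2$. This element is detected by $w_4$, and hence it vanishes. It follows that $TL\otimes\mathbb{C}\cong f^*TM\otimes \mathbb{C}$. By the Gromov-Lees h-principle \cite{EM}, $f$ is homotopic to a Lagrangian immersion $L\to T^*M$ with transverse double points. It extends to a symplectic immersion of a small disk bundle $D^*L$.

The map $f$ is an isomorphism on $\pi_1$ and preserves $w_1$. The two sheets at a double point can thus be joined by an arc in $L$ with null-homotopic image, which is unique up to homotopy. Transporting a local orientation along this arc gives the double point a sign. Let $\mu$ be the sum of the signs. Up to a common sign, the self-intersection number of a generator of $H_4(T^*M;\Z^{w_1})$ is $\chi(L)\pm2\mu$ when computed with the immersion, and $\chi(M)$ when computed with the zero section. Hence $\mu=0$. The Whitney trick now gives a regular homotopy from the immersion of $D^*L$ to an embedding $e$ into the interior of a disk bundle $D^*M$.

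The zero section has codimension four, so the complement of the interior of $e(D^*L)$ and both of its boundary components have fundamental group $\pi_1(M)$. By excision and duality this complement is an h-cobordism, and its torsion vanishes because $f$ is simple. By the s-cobordism theorem, $e$ is isotopic to a diffeomorphism $D^*L\to D^*M$. Pulling back the symplectic form along the regular homotopy and the isotopy gives the required homotopy of 2-forms. Finally, pass to the interiors.
\end{proof}

\subsection{Tubes and generating functions}\label{Section Tubes}
Let $\tau$ be the first coordinate of $\R^k$. A \emph{tube} of index $j$ is a submanifold of $\R^k$ that is obtained by a compactly supported isotopy from the half-space $\{\tau\le0\}$ with a trivial $j$-handle attached. Letting $j$ and $k-j$ tend to infinity gives Waldhausen's stable space of tubes $\cT$ \cite{Waldhausen}. Attaching the handle along a linear subspace defines the \emph{rigid tube map} $BO\to\cT$.

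A \emph{tube function} over $M$ is a smooth function $\varphi:M\times\R^k\to\R$ that equals $\tau$ outside a compact set, such that $0$ is a regular value of each $\varphi_x$ and each $\{\varphi_x\le0\}$ is a tube. It determines a map $M\to\cT$. It \emph{generates} $L\subset T^*M$ if its fiberwise gradient is transverse to zero on $\{\varphi\le0\}$, and $(x,v)\mapsto(x,\partial_x\varphi)$ maps the zeros in $\{\varphi\le0\}$ diffeomorphically onto $L$. The functions in \cite{ACGK} take this form after a fiberwise shear.

\begin{theorem}\label{Theorem ACGK}
Abouzaid-Courte-Guillermou-Kragh \cite{ACGK}. Let $L\subset T^*M$ be a nearby Lagrangian.

$\bullet$ The composition of the stable Gauss map $L\to U/O\simeq B(\Z\times BO)$ with $B(\Z\times BO)\to B(\Z\times BG)$ is null-homotopic.

$\bullet$ If the stable Gauss map is null-homotopic, then $L$ is generated by a tube function.
\end{theorem}

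The first clause is \cite[Theorem B]{ACGK}. The second is \cite[Theorem D]{ACGK} combined with the untwisting in the proof of \cite[Theorem E]{ACGK}, which uses only a null-homotopy of the Gauss map.

We need two more facts from \cite[Sections 3 and 4]{ACGK}. Adding a non-degenerate quadratic form to a tube function, with a cut-off at infinity, stabilizes its tubes and does not change the Lagrangian that it generates. Also, a rigid family of tubes comes from a tube function that has exactly one critical point in each tube, and this point is non-degenerate.

\begin{theorem}\label{Theorem Rognes}
Waldhausen \cite{Waldhausen}, B\"okstedt-Waldhausen \cite{BW}, Rognes \cite{Rognes}. The pair $(\cT,BO)$ is 3-connected.
\end{theorem}

Indeed, the rigid tube map is a map over $BG$. On homotopy fibers it induces the Hatcher-Waldhausen map from $G/O$ to the stable h-cobordism space of a point. In degrees $0,1,2,3$ the homotopy groups of both spaces are $0,0,\Z/2,0$, and the map is an isomorphism on them. A table can be found in the appendix of \cite{Kragh}.

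\begin{lemma}\label{Lemma Tubes}
Let $M$ be a closed 4-manifold, $D^4\subset M$ a ball and $L\subset T^*M$ a nearby Lagrangian. There are tube functions $\varphi_0,\varphi_1:M\times\R^k\to\R$ with the following properties.
\begin{itemize}
\item The function $\varphi_0$ generates $L$.
\item The function $\varphi_1$ has a single critical point in each tube, and it is non-degenerate.
\item The two families of tubes are homotopic over $M\setminus \operatorname{int}D^4$.
\item The index $j$ and the dimension $k$ are even, and $k\geq6$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $U/O\to B(\Z\times BG)$ is an isomorphism on $\pi_i$ for $i\le3$, and $\pi_4(U/O)=0$. A map from a 4-complex to $U/O$ is therefore null-homotopic as soon as its composition with this map is. Theorem \ref{Theorem ACGK} provides $\varphi_0$.

The punctured manifold is homotopy equivalent to a 3-complex. By Theorem \ref{Theorem Rognes}, the restriction to it of the map $M\to\cT$ lifts to $BO$ up to homotopy. The lift extends over $D^4$ since $\pi_3(BO)=0$, and the extension provides $\varphi_1$. After stabilizing both functions, the homotopy takes place among tubes in a fixed $\R^k$. Further stabilizations arrange the last property.
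\end{proof}

\subsection{The quadratic kernel of a framed submanifold}\label{Section Kernel}
Let $N$ be a compact connected $m$-manifold with fundamental group $\pi$. A tilde denotes the $\pi$-cover of a space over $N$. Chain complexes are based complexes over $\Z[\pi]$, with the involution twisted by $w_1(N)$, and tensor products are taken over $\Z[\pi]$.

For a subcomplex $\cZ\subset\cY\otimes\cY$ that is invariant under transposition, let $\cZ_h$ be its complex of homotopy orbits and let $\tr:\cZ_h\to\cZ$ be the transfer. A quadratic structure on $\cY$ in the sense of Ranicki \cite{Ranicki1} is a cycle $\psi\in(\cY\otimes\cY)_h$. Its duality map is the slant product with $\tr\psi$. If $\cY$ is the reduced chain complex of a pointed $\pi$-space $Y$, then $(\cY\otimes\cY)_h$ computes the twisted homology of the homotopy orbits of $Y\wedge Y$ under $\pi\times\Z/2$.

Let $k$ be even, and let $W\subset N\times\R^k$ be a compact framed $m$-dimensional submanifold with $\partial W=W\cap(\partial N\times\R^k)$. Suppose that the projection $f:W\to N$ has degree one. Then $f$ is a normal map, and its Umkehr map is the Pontryagin-Thom collapse
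\[
\Phi:S=\wt N_+\wedge S^k\longrightarrow T=\wt W_+\wedge S^k .
\]
Let $P=\wt N_+\wedge S^k\wedge S^k$, with the involution that exchanges the two spheres. Write its points as $(x,z+u,z-u)$, so that the fixed set $\{u=0\}$ is $S$. Define two equivariant maps $P\to T\wedge T$ by
\begin{equation}\label{Map p}
\begin{aligned}
p(x,z+u,z-u)&=((y,t+u),(y,t-u)),\quad\text{where }\Phi(x,z)=(y,t),\\
q(x,z+u,z-u)&=(\Phi(x,z+u),\Phi(x,z-u)).
\end{aligned}
\end{equation}
They agree on $S$, so they have a difference $P/S\to T\wedge T$. This is the \emph{geometric Hopf invariant} of $\Phi$.

The quotient of $P/S$ by $\pi\times\Z/2$ is the one-point compactification of a manifold of dimension $d=m+2k$, whose boundary lies over $\partial N$. It has a fundamental class. Let $CS$ be the cone on $S$, and let $K=T\cup_\Phi CS$.

\begin{theorem}\label{Theorem CR}
Ranicki \cite{Ranicki1}, Crabb-Ranicki \cite{CR}. The geometric Hopf invariant induces the quadratic construction of $\Phi$. Consequently, the quadratic kernel of $f$ is, up to sign and a shift of degrees by $k$, the chain complex of $K$ with the image of the fundamental class under $P/S\to T\wedge T\to K\wedge K$. If $f$ is a simple homotopy equivalence on the boundary, then the class of the kernel in $L^s_m(\Z[\pi])$ is Wall's surgery obstruction.
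\end{theorem}

These constructions are natural, so they also describe the quadratic pair formed by the kernels of $f$ and $\partial f$. The shift by $k$ is harmless because of the periodicity of the L-groups.

\begin{lemma}\label{Lemma Kernel}
The quadratic structure in Theorem \ref{Theorem CR} is, up to sign, the image of the fundamental class of $P\cup CS\simeq P/S$ under the map $P\cup CS\to K\wedge K$ that is $p$ on $P$ and the diagonal on $CS$.
\end{lemma}

\begin{proof}
In $K\wedge K$, the map $q$ factors through the equivariantly contractible space $CS\wedge CS$, and it is the diagonal on $S$. The half of the difference that is given by $q$ can thus be replaced, up to equivariant homotopy, by the diagonal of $CS$.
\end{proof}

\subsection{Generating functions and surgery obstructions}\label{Section Vanishing}
Let $E\subset N\times\R^k$ be a smooth sub-bundle with compact $k$-dimensional fibers, whose fiberwise boundary is split as $\partial_-E\sqcup\partial_+E$. Assume that $H_*(E_x,\partial_-E_x;\Z)$ is a single copy of $\Z$ in degree $j$, and that $j$ and $k$ are even.

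A smooth function $F:E\to[0,1]$ is \emph{admissible} if $F^{-1}(0)=\partial_-E$, $F^{-1}(1)=\partial_+E$, and its fiberwise gradient $g:E\to\R^k$ has no zeros on $\partial_\pm E$. Admissible functions form a convex set. Put $W=g^{-1}(0)$. A \emph{chord} is a pair of distinct points $(x,v),(x,v')\in W$ at which $\partial_xF$ takes the same value. Its \emph{length} is $F(x,v)-F(x,v')$.

Call $F$ \emph{generic} if $(E,F)$ is a product over a collar of $\partial N$, the map $g$ is transverse to zero, and no chord has length zero. The last condition imposes $m+2k+1$ equations on $m+2k$ variables, so multijet transversality achieves genericity. For a generic $F$, the submanifold $W$ is framed by $g$. The projection $f:W\to N$ has degree $\chi(E_x,\partial_-E_x)=1$.

Suppose that $\partial N=\partial_0N\sqcup\partial_1N$, where $\partial_1N$ is simply connected and $f$ is a simple homotopy equivalence over $\partial_0N$. The kernel of $f$ then defines an element $\sigma(f)$ of the relative group in the exact sequence \cite[Chapter 2]{Ranicki2}
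\begin{equation}\label{Sequence}
L_m(\Z)\longrightarrow L^s_m(\Z[\pi])\longrightarrow L^s_m(\Z\to\Z[\pi]).
\end{equation}
If $\partial_1N$ is empty, then $\sigma(f)$ denotes the surgery obstruction in the middle group.

\begin{proposition}\label{Proposition Vanishing}
In this situation, if the generic admissible function $F$ has no chords over $\partial_0N$, then $\sigma(f)=0$.
\end{proposition}

\begin{proof}
\emph{Step 1. The difference function.} Let $B=E\times_NE$, with the involution $\iota(x,v,v')=(x,v',v)$ and the function
\[
\Delta(x,v,v')=F(x,v)-F(x,v').
\]
Put $\partial_-B=(\partial_-E\times_NE)\cup(E\times_N\partial_+E)$. The fiberwise boundary of $B$ is $\partial_-B\cup\iota(\partial_-B)$. We have $\Delta\le0$ on $\partial_-B$. Equality holds only on the corners $\partial_-E\times_N\partial_-E$ and $\partial_+E\times_N\partial_+E$, near which $\Delta$ is a difference of two collar coordinates. The critical points of $\Delta$ are the chords and the points of the diagonal copy of $W$.

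Near $W$, write $v=z+u$ and $v'=z-u$, and set
\[
h(x,z,u)=\frac12\int_{-1}^1g(x,z+su)\,ds .
\]
Then $h$ is even in $u$, $h(x,z,0)=g(x,z)$ and $\Delta=2\langle u,h\rangle$. Choose a smooth retraction $r(x,z)$ of a neighborhood of $W$ in $E$ onto $W$, compatible with the collar. Put $a=h+u$ and $b=h-u$. Since $g$ is transverse to zero, $(r,a,b)$ are coordinates near $W$. For a small $\rho>0$ they identify a neighborhood $U$ of $W$ with $W\times\{|a|\le\rho\}\times\{|b|\le\rho\}$, and there
\[
2\Delta=|a|^2-|b|^2,\qquad \iota(r,a,b)=(r,b,a).
\]

Let $B_-$ be the closure of $\{\Delta\le0\}\setminus U$, and let $B_+=\iota(B_-)$. No chord has length zero, so $B_-$ and $B_+$ are compact $d$-manifolds with corners. We have
\[
B=B_-\cup U\cup B_+,\qquad \partial_-B\subset B_-,\qquad B_-\cap U=\{|b|=\rho\}.
\]

\emph{Step 2. A filtered contractible complex.} The diagonal $E\subset B$ lies in $B_-\cup U$, and its fiberwise boundary lies in $\partial_-B$. Collapsing $\wt N\times\R^k$ onto $\wt E$ and including the diagonal defines a map
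\[
\delta:S\to(\wt B_-\cup\wt U)/\partial_-\wt B .
\]
Consider the pointed $\pi$-spaces $X_-\subset X_0\subset X$ given by
\[
X_-=\wt B_-/\partial_-\wt B,\quad
X_0=\big((\wt B_-\cup\wt U)/\partial_-\wt B\big)\cup_\delta CS,\quad
X=\big(\wt B/\partial_-\wt B\big)\cup_\delta CS .
\]
Triangulate all the manifolds compatibly, and let $\cC_-\subset\cC_0\subset\cC$ be the reduced cellular chain complexes. Put $\cK=\cC_0/\cC_-$ and $\cD=\cC/\cC_-$. A prime will denote the same object formed over $\partial N$. It is formed one component at a time, over the group ring of that component. We record three facts.

(a) \emph{The complexes $\cC$ and $\cC'$ are contractible with zero torsion.} Over a point $x$, the map $\delta$ into $B/\partial_-B$ is
\[
S^k\to E_x/\partial E_x\to(E_x/\partial_-E_x)\wedge(E_x/\partial_+E_x).
\]
By Lefschetz duality, the reduced homology of the target is a single $\Z$ in degree $k$, generated by the image of $[S^k]$. Now filter by the cells of $N$. On each subquotient we get a chain equivalence that is induced from $\Z$, and so it is simple.

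(b) \emph{The complex $\cK$ is that of the kernel of $f$.} Use $\R^k/\{|t|\geq\rho\}$ as the model for the sphere in $T$. The coordinates $(r,b)$ give a simple homotopy equivalence $\theta:\wt U/\{|b|=\rho\}\to T$. On the diagonal we have $b=g$, so $\theta\circ\delta=\Phi$. Thus $\theta$ extends to a simple homotopy equivalence $X_0/X_-\to K$.

(c) \emph{Over $\partial_0N$, the complexes $\cC'_-$ and $\cD'$ are contractible with zero torsion.} Here $\Delta$ has no critical points outside $W$. Choose a vector field that strictly decreases $\Delta$ outside $W$, equals $(0,-a,b)$ on $U$, and is the negative fiberwise gradient of $\Delta$ near the fiberwise boundary. It points strictly out of $B$ along the faces of $\partial_-B$. A trajectory that starts in $B_-$ stays there until it reaches $\partial_-B$, which it does in finite time. This defines a retraction $B_-\to\partial_-B$ whose point inverses are arcs or points. Such a map is a simple homotopy equivalence \cite{Chapman}. The claim about $\cD'$ then follows from (a).

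\emph{Step 3. The quadratic structure.} Collapse $P$ onto $\wt B$ and send $\beta\in\wt B$ to $(\iota\beta,\beta)\in X\wedge X$. This is well defined, because the fiberwise boundary of $B$ is $\partial_-B\cup\iota(\partial_-B)$. On $S$ it is $(\delta,\delta)$, so it extends over $CS$ by the diagonal. Since $B=B_-\cup U\cup B_+$, we obtain an equivariant map
\[
\gamma:P\cup CS\longrightarrow(X_0\wedge X_0)\cup(X_-\wedge X)\cup(X\wedge X_-).
\]
Let $\cZ=\cC_0\otimes\cC_0+\cC_-\otimes\cC+\cC\otimes\cC_-$. The fundamental class of $P\cup CS$ gives a chain $\zeta\in\cZ_h$ of degree $d$ with $\partial\zeta\in\cZ'_h$.

We claim that the image of $\zeta$ in $(\cK\otimes\cK)_h$ represents the quadratic kernel of $f$, up to sign. The composition of $\gamma$ with the collapse onto $(X_0/X_-)\wedge(X_0/X_-)$ and with $\theta\wedge\theta$ is the diagonal on $CS$. On $P$ it is constant outside $\wt U$, and on $\wt U$ it is
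\[
(x,z+u,z-u)\mapsto((r,h+u),(r,h-u)).
\]
Replace $h(x,z,u)$ by $h(x,z,su)$ and let $s$ go from $1$ to $0$. For $\rho$ small this is an equivariant homotopy of collapse maps. It is stationary on $S$ and compatible with $\partial N$, and it ends at the map $p$ of (\ref{Map p}). The claim follows from Lemma \ref{Lemma Kernel}.

\emph{Step 4. The null-cobordism.} By (a), there are chains $y'\in(\cC'\otimes\cC')_h$ and $y\in(\cC\otimes\cC)_h$ such that
\[
\partial y'=\partial\zeta,\qquad\partial y=\zeta-y'.
\]
Project these chains modulo $\cC_-$. They make the square
\begin{equation}\label{Triad}
\begin{array}{ccc}\cK'&\longrightarrow&\cK\\ \downarrow&&\downarrow\\ \cD'&\longrightarrow&\cD\end{array}
\end{equation}
into a quadratic triad of dimension $d+1$, whose top row is the kernel of $f$. We check that this triad is simple Poincar\'e.

Put $\cQ=\cC/(\cC_0+\cC')=\cD/(\cK+\cD')$. The duality map $\cD^{d+1-*}\to\cQ$ is the slant product with the image of $\tr y$ in $\cD\otimes\cQ$. Consider the exact sequence
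\[
0\to\cC_-\otimes\cQ\to\cC\otimes\cQ\to\cD\otimes\cQ\to0 .
\]
In $\cC\otimes\cQ$, the chain $\tr y'$ vanishes and the image of $\cZ$ is $\cC_-\otimes\cQ$. So the connecting homomorphism takes the class of $\tr y$ to the class of $\tr\zeta$. By (a), the connecting map from $\cD$ to the suspension of $\cC_-$ is a simple equivalence. It therefore suffices to show that the slant product with $\tr\zeta$ is a simple equivalence $\cC_-^{d-*}\to\cQ$.

The involution $\iota$ identifies $\cC_-$ with the chain complex of the pair $(B_+,\iota(\partial_-B))$. By excision, $\cQ$ is the chain complex of $B_+$ relative to the rest of $\partial B_+$. The chain $\tr\zeta$ is the image under $\gamma$ of the ordinary fundamental class of $P\cup CS$, and only $B_+$ contributes to its image in $\cC_-\otimes\cQ$. This image is the diagonal of the fundamental class of $B_+$. The slant product with it is the Poincar\'e-Lefschetz duality of a compact manifold triad, which is a simple equivalence \cite[Theorem 2.1]{Wall2}.

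The same argument over $\partial N$, with $y'$ and $\partial\zeta$ in place of $y$ and $\zeta$, shows that $\cK'\to\cD'$ is a simple Poincar\'e pair. Over $\partial_0N$, both $\cK'$ and $\cD'$ are contractible with zero torsion, by hypothesis and by (c). Over $\partial_1N$, this pair is defined over $\Z$. Hence (\ref{Triad}) is a null-cobordism of the representative of $\sigma(f)$.
\end{proof}

\subsection{Connected sums of homotopy projective spaces}\label{Section Sums}
The $\eta$-invariant of $R_i$ does not determine $i$. We localize it at each summand, using a version of Novikov's argument for signatures of hypersurfaces.

\begin{lemma}\label{Lemma Sums}
If $R_i$ and $R_{i'}$ are smoothly h-cobordant, then $i=i'$.
\end{lemma}

\begin{proof}
Let $H$ be an h-cobordism between them. The group $\pi=\pi_1(H)$ is a free product of $\ell$ copies of $\Z/2$. At each end of $H$, the summands correspond bijectively to the conjugacy classes of subgroups of order two. Fix such a subgroup $\Gamma=\{1,\alpha\}$, and let $J$ and $J'$ be the corresponding summands of $R_i$ and $R_{i'}$. We will show that $\eta(J)=\pm\eta(J')$. This proves the lemma, since $\eta(\R P^4)=\pm\frac18$ and $\eta(Q)=\pm\frac98$.

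Let $H_\Gamma=\wt H/\Gamma$. It has a $\Pin^+$-structure, because $w_2(H)=0$. The cover of $R_i$ in $\partial H_\Gamma$ is exhausted by compact submanifolds $C$ that are bounded by 3-spheres. Capping these spheres with balls gives a connected sum $\widehat C$ of $J$ with homotopy 4-spheres, so $\eta(\widehat C)=\pm\eta(J)$. Define $C'$ and $\widehat C'$ likewise at the other end.

Choose a $\pi$-equivariant map from $\wt H$ to the Bass-Serre tree of the star-shaped graph of groups with trivial central group and $\ell$ leaves $\Z/2$. This map is proper. The element $\alpha$ fixes a single vertex and exchanges the two components of its complement. Hence there is a compact set $H_0\subset H_\Gamma$ whose complement lifts to a disjoint union $O\sqcup\alpha O$ of open subsets of $\wt H$.

Choose $C$ and $C'$ so that their interiors contain $H_0\cap\partial H_\Gamma$. By transversality there is a compact 5-dimensional submanifold $H_1\subset H_\Gamma$ that is a neighborhood of $H_0$ and meets $\partial H_\Gamma$ in $C\sqcup C'$. Write $\partial H_1=C\cup V\cup C'$, and let $\widehat V$ be $V$ with its boundary spheres capped. Attaching 4-handles to $H_1$ along these spheres gives
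\begin{equation}\label{Eta Sum}
\eta(\widehat C)+\eta(\widehat V)+\eta(\widehat C')=0 .
\end{equation}

Lift $V$ to $O$. This lift splits $\wt H$ into two oriented manifolds $H_+$ and $H_-$, where $H_+$ is the part of $O$ that lies over the closure of $H_\Gamma\setminus H_1$. Orient $V$ as part of $\partial H_+$. Since $H_2(\wt H;\Q)=0$, the Mayer-Vietoris map
\[
H_2(V;\Q)\to H_2(H_+;\Q)\oplus H_2(H_-;\Q)
\]
is onto. So $H_2(V;\Q)$ is the sum of the kernels of the two component maps. Both kernels are isotropic for the intersection form, and hence $\widehat V$ has signature zero. The orientation and the $\Pin^+$-structure make $\widehat V$ a spin manifold, which is then a spin boundary. Thus $\eta(\widehat V)=0$, and (\ref{Eta Sum}) gives $\eta(J)=\pm\eta(J')$.
\end{proof}

\section{Proofs of the main results}\label{Section Proofs}

\subsection{Nearby Lagrangians and s-cobordisms: Proof of Theorem \ref{Theorem A}}
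Take $\varphi_0$ and $\varphi_1$ as in Lemma \ref{Lemma Tubes}. Let $N$ be $M\times[0,1]$ with the open ball $\operatorname{int}D^4\times(\frac13,\frac23)$ removed and the corners rounded. Put $\partial_0N=M\times\{0,1\}$ and $\partial_1N=S^4$. The lemma gives a smooth family of tubes over $N$ that agrees with the family of $\varphi_i$ near $M\times\{i\}$, for $i=0,1$.

Choose $c>0$ and an open ball $\Omega\subset\R^{k-1}$ so large that the following holds. Outside a compact subset of $(-c,c)\times\Omega$, all the tubes agree with $\{\tau\le0\}$ and both functions agree with $\tau$. Inside $(-c,c)\times\Omega$, we have $|\varphi_i|<c$. Regard $\Omega$ as a disk in $S^{k-1}$, and extend the tubes and the functions to $[-c,c]\times S^{k-1}$ by $\{\tau\le0\}$ and $\tau$. Embed $[-c,c]\times S^{k-1}$ in $\R^k$ as a spherical shell.

The extended tubes form a bundle $E\subset N\times\R^k$ as in Section \ref{Section Vanishing}, with $\partial_-E=\{\tau=-c\}$. The function $1+\varphi_i/c$ is admissible over $M\times\{i\}$. By convexity and transversality, these two functions extend to a generic admissible function $F$ on $E$. Let $f:W\to N$ be its normal map.

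Over $M\times\{0\}$, the map $f$ is the projection $L\to M$, which is a simple homotopy equivalence \cite{AK}. There are no chords there, because $L$ is embedded. Over $M\times\{1\}$, there is one critical point in each fiber, so $f$ is a diffeomorphism and again there are no chords. Proposition \ref{Proposition Vanishing} gives
\[
\sigma(f)=0\in L^s_5(\Z\to\Z[\pi]).
\]

Over $S^4$, the framed submanifold $W$ is classified by a map from $S^4$ to the degree one component of $\Omega^kS^k$. This map is null-homotopic, since $\pi_{k+4}(S^k)=0$ for $k\geq6$. We can therefore extend $W$ over the missing ball to a framed submanifold $\overline W\subset M\times[0,1]\times\R^k$. The projection $\overline W\to M\times[0,1]$ is a degree one normal map and a simple homotopy equivalence on the boundary.

The added piece lies over a simply connected ball. Hence the surgery obstruction of $\overline W$ maps to $\sigma(f)=0$ in (\ref{Sequence}). As $L_5(\Z)=0$, this obstruction vanishes. Surgery in the interior of the smooth 5-manifold $\overline W$ turns the normal map into a simple homotopy equivalence \cite[Theorem 3.2]{Wall2}. The result is the required s-cobordism.

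For the last statement, a symplectomorphism $T^*L\to T^*M$ maps the zero section to a Lagrangian whose projection to $M$ is a homotopy equivalence. Translating it by a suitable closed 1-form on $M$ makes it exact.
\hfill$\square$

\begin{remark}
Suppose that $L\subset T^*M$ is generated by a tube function whose tubes are stably rigid over all of $M$. Then no ball has to be removed, and the proof works in every dimension $n\geq4$. For $n\geq5$ it shows that the projection $L\to M$ is homotopic to a diffeomorphism.
\end{remark}

\subsection{Circle sums and cotangent bundles: Proof of Theorem \ref{Theorem B}}
The manifolds $M$ and $M'$ are homeomorphic by Theorem \ref{Theorem Stolz}, and a homeomorphism is a simple homotopy equivalence \cite{Chapman}. The first clause follows from Proposition \ref{Proposition Formal}.

If the second clause failed, Theorem \ref{Theorem A} would give an s-cobordism between $M$ and $M'$. Its second Stiefel-Whitney class vanishes, so it carries a $\Pin^+$-structure. Theorem \ref{Theorem Stolz} then gives $\eta(M)+1=\pm\eta(M)\bmod2\Z$. This forces $\eta(M)=\pm\frac12$, which was excluded.
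\hfill$\square$

\subsection{Stably diffeomorphic examples: Proof of Theorem \ref{Theorem C}}
The manifolds $R_i$ are homeomorphic because $Q$ is homeomorphic to $\R P^4$. By Theorem \ref{Theorem Stolz}, $Q\#11(S^2\times S^2)$ is stably diffeomorphic to $\R P^4\#K3$. Hence $R_{i+2}\#22(S^2\times S^2)$ is stably diffeomorphic to $R_i\#K3\#K3$. Since $R_i$ is non-orientable, we may reverse the orientation of one of the $K3$ summands. The manifold $K3\#\overline{K3}$ is stably diffeomorphic to $22(S^2\times S^2)$ by \cite{Wall1}. This proves Item (1).

Item (2) follows from Proposition \ref{Proposition Formal}. For Item (3), a symplectomorphism or an exact Lagrangian embedding would give an s-cobordism between $R_i$ and $R_{i'}$ by Theorem \ref{Theorem A}. Lemma \ref{Lemma Sums} then shows that $i=i'$.
\hfill$\square$

\end{document}
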